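# The Maharam type of a real-valued measurable cardinal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that forcing with a κ-complete ideal on κ is isomorphic to adding λ random reals or λ Cohen reals. We compute λ in ZFC, by a formula that does not mention the ideal. It follows that 2^κ = max(λ, 2^{<κ}), and that all atomless κ-additive probabilities on P(κ) are Maharam homogeneous and have the same Maharam type. The proof also answers Fremlin's Problem EG(h) and shows that 𝔡 < κ for every atomlessly measurable κ.

## 1. Introduction

Let κ be uncountable and let I be a proper κ-complete ideal on κ containing all singletons. Put B = P(κ)/I, and let j: V → N ⊆ V[G] be the generic ultrapower embedding. For an infinite cardinal λ, say that I has *type* λ if B is isomorphic to the measure algebra of 2^λ (the *random case*) or to its category algebra (the *Cohen case*).

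A *witnessing probability* is a κ-additive probability on P(κ) vanishing on singletons. If it is atomless, Maharam's theorem splits κ into countably many pieces, on each of which the null ideal has some type.

### Previous results

To my knowledge, the best previous results on λ are the following, all due to Gitik and Shelah. See [F1] and [F2, §543] for surveys.

* λ ≥ κ⁺ [GS1], and indeed λ ≥ min(2^κ, κ^{+ω}). Also, **if λ ≤ 2^{<κ} then 2^κ = 2^{<κ}** [GS2].
* If κ = 2^{ℵ₀}, then λ = 2^κ [GS3, Theorem 1.1]. More generally, λ = 2^κ if **both** of the following hold [GS3, Theorem 1.2]:

  (a) λ > 2^{<κ};

  (b) some condition forces j(κ) ≥ (2^κ)^V.
* If κ is two-valued measurable, then |j_U(μ)| does not depend on the nonprincipal κ-complete ultrafilter U on κ [GS4]. This answered a question of Fremlin. It shows that the Maharam type is independent of the measure in the models obtained by Solovay's construction [So]. Not every model arises in that way [GS3].

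### New results

Let 𝒦_s be the ideal of null Baire subsets of 2^s in the random case, and of meager Baire subsets in the Cohen case. Let cov(𝒦_s) be the least number of its members that cover 2^s. Put

$$\theta=\min\{\operatorname{cov}(\mathcal K_\delta):\omega\le\delta<\kappa\}.$$

A function is *covered* by a set of functions if its graph lies in the union of their graphs. For μ ≥ κ, let T(μ) be the least size of a family ℱ of functions κ → μ such that every function κ → μ is covered by fewer than κ members of ℱ.

**Theorem A.** *If I has type λ, then θ ≥ κ and*

$$\lambda=T(\theta).$$

*Moreover, it is forced that |j(λ)| = λ.*

**Corollary B.**

1. *If I has type λ, then 2^κ = max(λ, 2^{<κ}).*
2. *If I has type λ, then it is forced that j(κ) < λ⁺.*
3. *All atomless witnessing probabilities on κ are Maharam homogeneous and have isomorphic measure algebras.*

Thus **either** of (a) and (b) alone implies λ = 2^κ. Theorem A also determines λ when both fail.

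Two standard examples show the scope of part 1. Start with GCH and a measurable κ. After adding κ^{+κ} random reals, (a) holds and (b) fails. After adding κ^{+ω} random reals, λ = κ^{+ω} < 2^{<κ} = 2^κ, so the term 2^{<κ} cannot be dropped.

The proof has two further consequences.

**Theorem C.** *Suppose that I has type λ.*

1. *For any family of fewer than κ subsets of κ, none in I, there is a countable set meeting all of them.*
2. *In the random case, the dominating number 𝔡 is less than κ.*

Part 1 says that I is *supersaturated*. It answers Fremlin's Problem EG(h), which is Question 1.2 of Kumar and Raghavan [KR]. (A witnessing probability with an atom is purely atomic, and that case of the problem is trivial.)

The main new tool is Lemma 3, which gives Theorem C. Supersaturation then replaces the strong limit hypothesis in Shelah's revised GCH theorem (§5). Theorem A is proved in §6.

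## 2. Conventions

Fix I of type λ. By Ulam's theorem, κ is weakly inaccessible. A set is *small* if its size is less than κ. For subsets of κ, "positive" and "almost every" (a.e.) refer to I. Sets of coordinates s, t are infinite, and we omit the subscript of 𝒦 when it is clear.

We use the standard facts about generic ultrapowers by ccc ideals [So]. The model N is transitive and closed under κ-sequences in V[G]. The critical point of j is κ. Every name for a member of j(Y) is represented by a single function κ → Y in V.

"Fubini" means the Fubini or Kuratowski–Ulam theorem in the following form. If Z ⊆ 2^s × 2^t is Baire, with sections Z[x], then {x : Z[x] ∉ 𝒦} is Baire, and it belongs to 𝒦 exactly when Z does.

Representing the generators of B by subsets of κ gives a map π: κ → 2^λ such that E ↦ π⁻¹E induces an isomorphism from Baire(2^λ)/𝒦 onto B. Write π_s(α) = π(α)↾s. In the random case, m denotes product measure, and ν is the probability with null ideal I such that ν(π⁻¹E) = m(E).

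Call f: κ → 2^s *generic* if f⁻¹Z ∈ I for all Z ∈ 𝒦_s. Each π_s is generic.

For small s we have two parametrization facts.

**(P1)** Every f: κ → 2^s equals F∘π_t a.e., for some t ⊆ λ with |t| ≤ |s| and some Baire measurable F: 2^t → 2^s.

**(P2)** If Z_α ⊆ 2^s is Baire for each α < κ, then there are a countable t ⊆ λ and a Baire Z ⊆ 2^t × 2^s with Z_α = Z[π_t(α)] for a.e. α.

For (P1), treat each coordinate separately and use κ-completeness. For (P2), note that a function from κ to a small set takes only countably many values outside some member of I. So, outside a member of I, the Z_α depend on one countable set of coordinates and have bounded Borel rank. Take a universal set of that rank and apply (P1) to the codes.

## 3. Small families of test sets

Fix a small s. A *law* on 2^s is an ideal of Baire sets of the form

$$L_F=\{Z:F^{-1}Z\in\mathcal K_t\},$$

where |t| ≤ |s| and F: 2^t → 2^s is Baire measurable. By adding dummy coordinates we may take t = s. Every law is a proper ccc σ-ideal.

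If A is positive and f: κ → 2^s, then {Z : A ∩ f⁻¹Z ∈ I} is a law, which we call *the law of f on A*. To see this, write f = F∘π_t and A = π_t⁻¹E modulo I. Then compose F with a Baire measurable φ: 2^t → E such that φ⁻¹D ∈ 𝒦 iff D ∩ E ∈ 𝒦. Such a φ exists by the usual isomorphism theorems, applied on a countable support of E.

A Baire set *carries* L if its complement is in L. Two laws are *orthogonal* if a member of one carries the other. An arbitrary set X ⊆ 2^s is *L-positive* if no member of L contains it.

A law L is orthogonal to all but countably many members of any pairwise orthogonal family of laws. Indeed, by ccc each member L′ has a carrier that is least modulo L. These carriers are pairwise disjoint modulo L, and the carrier of L′ lies outside L unless L′ is orthogonal to L.

The first lemma is a version of Kunen's Fubini inequality (see [F2, §543]).

**Lemma 1.** *Let L be a law and let Z_α ∈ L for α < κ. There is W ∈ L such that, for each x ∉ W, we have x ∉ Z_α for a.e. α.*

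*Proof.* Let L = L_F, and take t and Z from (P2). Put Z′ = {(u,v) : (u,F(v)) ∈ Z}. The Baire set {u : Z′[u] ∉ 𝒦} has π_t-preimage in I, so it is in 𝒦. Hence Z′ ∈ 𝒦. By Fubini in the other direction,

$$W=\{x:\{u:(u,x)\in Z\}\notin\mathcal K\}$$

belongs to L. This W works because π_t is generic. ∎

**Lemma 2.** *Let X ⊆ 2^s be small. Every pairwise orthogonal family of laws for which X is positive is small.*

*Proof.* Suppose that L_α = L_{F_α} (α < κ) is a counterexample, with F_α: 2^s → 2^s. Apply (P2) to each coordinate. This gives t ⊆ λ with |t| ≤ |s| and a Baire measurable F: 2^t × 2^s → 2^s such that F_α = F(π_t(α), ·) for a.e. α. Put L = L_F. By Fubini, each member of L belongs to L_α for a.e. α.

For all but countably many α, we can choose Z_α ∈ L carrying L_α. For the others put Z_α = ∅. Take W ∈ L from Lemma 1. Since X is small, for a.e. α the set Z_α misses all of X∖W. Thus, for a.e. α,

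$$X\subseteq W\cup(2^s\setminus Z_\alpha)\in L_\alpha,$$

a contradiction. ∎

**Lemma 3 (test sets).** *Let 𝒜 be any family of Baire subsets of 2^s. One can assign to each small X ⊆ 2^s a small family 𝒜(X) ⊆ 𝒜 with the following property.*

*Let f: κ → 2^s and ρ < κ. Let 𝒫 be a family of small subsets of 2^s such that each image f[β], for β < κ, is covered by at most ρ members of 𝒫. If f⁻¹Z is positive for some Z ∈ 𝒜, then it is positive for some Z ∈ ⋃_{X∈𝒫} 𝒜(X).*

*Proof.* Consider the laws L that are carried by a member of 𝒜 and for which X is L-positive. Choose a maximal pairwise orthogonal family ℒ_X of these. It is small by Lemma 2. Let 𝒜(X) consist of one carrier from 𝒜 for each member of ℒ_X.

Suppose that Z₀ ∈ 𝒜 and A = f⁻¹Z₀ is positive. Let L be the law of f on A. It is carried by Z₀.

We claim that some X ∈ 𝒫 is L-positive. Otherwise, for each β < κ we have f[β] ⊆ ⋃_{i<ρ} Z_{β,i} with Z_{β,i} ∈ L. For each i, Lemma 1 applied to ⟨Z_{β,i} : β < κ⟩ gives W_i ∈ L. By κ-completeness, there is α ∈ A with f(α) ∉ ⋃_i W_i. By κ-completeness again, f(α) ∉ ⋃_i Z_{β,i} for a.e. β. But this fails for every β > α.

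Take X as in the claim. By maximality, L is not orthogonal to some L′ ∈ ℒ_X. The chosen carrier Z ∈ 𝒜(X) of L′ is therefore not in L, so f⁻¹Z is positive. ∎

When 𝒜 = 𝒦 we write 𝒦(X), and fix these assignments once and for all.

**Proof of Theorem C(2).** Regard ω^ω as a G_δ subspace of 2^ω, and let 𝒜 be the family of its compact subsets. If 𝔡 ≥ κ, we can recursively choose f(α) ∈ ω^ω outside all members of ⋃_{β≤α} 𝒜(f[β]). Each member of each 𝒜(f[β]) then has bounded preimage. By Lemma 3 with 𝒫 = {f[β] : β < κ}, every compact set has null preimage. This contradicts the inner regularity of the Borel probability νf⁻¹ on ω^ω. ∎

## 4. Supersaturation

**Lemma 4.** *Let s, t ⊆ λ be small, let A₀ ∈ I, and let W ⊆ 2^s × 2^t be a Baire set outside 𝒦. There is h: κ → κ∖A₀ such that f_h = (π_s, π_t∘h) is generic and f_h⁻¹W is positive.*

*Proof.* Define h(α) recursively. At stage α put x = π_s(α), and choose h(α) ∉ A₀ so that:

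* π_t(h(α)) ∉ Z[x] whenever Z ∈ ⋃_{β≤α} 𝒦(f_h[β]) and Z[x] ∈ 𝒦;
* π_t(h(α)) ∈ W[x] if W[x] ∉ 𝒦.

This is possible by κ-completeness. By Fubini, each Z ∈ 𝒦(f_h[β]) has Z[π_s(α)] ∈ 𝒦 for a.e. α, and so f_h⁻¹Z ∈ I. Lemma 3 now shows that f_h is generic. By Fubini again, W[π_s(α)] ∉ 𝒦 on a positive set of α. ∎

In particular, **λ ≥ κ**. Otherwise take s = λ and t = ω. By (P1), f_h then takes its values a.e. in the graph of a Baire measurable function, and such a graph is in 𝒦.

It follows that **θ ≥ κ**, because π_δ is generic for δ < κ and I is κ-complete.

**Proof of Theorem C(1).** Let A_i (i < τ) be positive, where τ < κ. Choose a small t ⊆ λ, Baire sets E_i ⊆ 2^t and A₀ ∈ I such that A_i and π_t⁻¹E_i agree outside A₀ for every i.

For each small s ⊆ λ there is a countable set H(s) of functions h: κ → κ∖A₀ such that

(∗) for every Baire W ⊆ 2^s × 2^t outside 𝒦, there is h ∈ H(s) with f_h⁻¹W positive.

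Indeed, the law of a generic f_h has a least carrier modulo 𝒦. By Lemma 4 these carriers have supremum 1, and by ccc countably many of them suffice.

Build a continuous increasing sequence ⟨s_γ : γ < ω₁⟩ of small subsets of λ such that s_{γ+1} supports the class of h⁻¹A_i in B, for all h ∈ H(s_γ) and i < τ. Put

$$R_{i,\gamma}=\Big\{\alpha: h(\alpha)\notin A_i\text{ for all }h\in\bigcup_{\beta<\gamma}H(s_\beta)\Big\}.$$

The class of R_{i,γ} is supported by s_γ. It suffices to find γ < ω₁ with R_{i,γ} ∈ I for all i. For then we can pick α ∉ ⋃_i R_{i,γ}, and the countable set {h(α) : h ∈ H(s_β), β < γ} meets every A_i.

*Cohen case.* Take γ = ω. If R_{i,ω} is positive, then modulo I it contains π_{s_n}⁻¹E for some n and some nonempty clopen E. Applying (∗) to E × E_i contradicts the definition of R_{i,ω}.

*Random case.* By (∗), m is absolutely continuous with respect to a convex combination of the measures νf_h⁻¹, for h ∈ H(s_γ). So for each n ≥ 1 there is a rational ε(γ,n) > 0 such that

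$$m(W)\ge 1/n\quad\Longrightarrow\quad \nu\Big(\bigcup_{h\in H(s_\gamma)}f_h^{-1}W\Big)\ge\varepsilon(\gamma,n).$$

Choose γ₀ < ω₁ such that, for every n, the function ε(·,n) is constant on an infinite subset of γ₀.

Suppose that R_{i,γ₀} is positive, and take n with ν(R_{i,γ₀})ν(A_i) ≥ 1/n. For γ < γ₀, write R_{i,γ} = π_{s_γ}⁻¹E modulo I, and use W = E × E_i. We get

$$\nu(R_{i,\gamma}\setminus R_{i,\gamma+1})\ge\varepsilon(\gamma,n).$$

These sets are pairwise disjoint, and infinitely many have measure at least a fixed positive number. This is impossible. ∎

**Lemma 5.** *Let u be small.*

1. *Every set 𝒢 of ordinal-valued functions on u has a small subset 𝒢₀ such that each g ∈ 𝒢 is pointwise at least the minimum of some nonempty countable subset of 𝒢₀.*
2. *Every family of subsets of u has a small subfamily such that each member of the family is covered by countably many members of the subfamily.*

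*Proof.* If (1) fails, choose g_α ∈ 𝒢 (α < κ), none of which dominates the minimum of countably many predecessors. For i ∈ u, let γ_i be least such that A_i = {α : g_α(i) < γ_i} is positive. Let C be a countable set meeting every A_i.

If α ∈ A_i, then minimality of γ_i gives g_β(i) ≥ g_α(i) for a.e. β. Hence g_β ≥ min_{α∈C} g_α for a.e. β, a contradiction.

For (2), apply (1) to the characteristic functions of the complements. ∎

We need the bound in (2) to be uniform. The next argument is a variant of the preservation of supersaturation by Cohen and random forcing (see [KR]).

**Lemma 6.** *For each τ < κ there is τ′ < κ such that, for u = τ, the subfamily in Lemma 5(2) can always be chosen of size at most τ′.*

*Proof.* Call a sequence of subsets of τ *free* if no term is covered by countably many earlier terms. If the lemma fails, there are free sequences of every length below κ. So it is forced that N contains a free sequence ⟨e_β : β < κ⟩. Let b_{β,i} ∈ B be the Boolean value of "i ∈ e_β".

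We find a countable C ⊆ κ such that, for each i < τ,

$$b_{\beta,i}\le c_i:=\bigvee_{\gamma\in C}b_{\gamma,i}\quad\text{for a.e. }\beta.\tag{1}$$

By κ-completeness, some β > sup C then satisfies this inequality for all i, which contradicts freeness.

Let C be the union of an increasing sequence of countable sets C_n, chosen using Theorem C(1) as follows. Put C₀ = ∅ and c_{i,n} = ⋁_{γ∈C_n} b_{γ,i}.

*Random case.* Let C_{n+1} meet every positive set of the form {β : ν(b_{β,i}∖c_{i,n}) > 1/k}. If (1) fails for i, then for some k we have ν(b_{β,i}∖c_i) > 1/k on a positive set. So ν(c_{i,n+1}) > ν(c_{i,n}) + 1/k for all n, which is impossible.

*Cohen case.* Choose countable supports t_{i,n} of c_{i,n}, increasing in n. Let C_{n+1} meet every positive set of the form {β : b_{β,i} ∧ p ≠ 0}, where p is clopen and supported by t_{i,n}. The complement of c_i is a countable join of clopen sets p, each supported by some t_{i,n}. For each of these, b_{β,i} ∧ p = 0 for a.e. β, since otherwise c_i ∧ p ≠ 0. This gives (1). ∎

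## 5. Covering families and the size of ultrapowers

For an infinite cardinal ρ < κ, a *ρ-cover* of a set Y is a family of small subsets of Y such that every small subset of Y is covered by at most ρ of them.

We use one result from pcf theory, Shelah's cov versus pp theorem ([S1, II.5.4]; see also [E, Theorem 1]). For cardinals ℵ₁ ≤ τ < κ < γ, it states that

$$\operatorname{cov}(\gamma,\kappa^+,\tau^+,\aleph_1)=\gamma+\sup\{\operatorname{pp}_{\Gamma(\tau^+,\aleph_1)}(\chi):\kappa<\chi\le\gamma,\ \aleph_1\le\operatorname{cf}\chi\le\tau\}.$$

We need only the following consequence. For each cardinal μ ≥ γ, at least one of these holds:

* **(i)** There is a family of at most μ subsets of γ, each of size at most κ, such that every subset of γ of size at most τ is covered by countably many of them.
* **(ii)** There are a proper σ-ideal J on τ and a <_J-increasing sequence of length μ of functions τ → γ.

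The next proposition is the covering form of the revised GCH theorem [S2], with κ in place of a strong limit cardinal. A local form is used in [GS3]. The choice of a minimal function follows Shelah's argument as presented in [AM]. Lemmas 5 and 6 replace its counting steps.

**Proposition 7.** *Every nonempty set Y has, for some ρ < κ, a ρ-cover of size at most |Y|.*

*Proof.* We use induction on μ = |Y|, and take Y = μ. For μ < κ use {μ}, and for μ = κ use the proper initial segments. Let μ > κ.

Suppose first that cf μ ≠ κ. Then a single ρ < κ works for cofinally many ordinals γ < μ. Take the union of their covers, increasing ρ to at least cf μ if cf μ < κ.

Now let cf μ = κ. Suppose that (i) holds for all cardinals τ, γ with ℵ₁ ≤ τ < κ < γ < μ. Enumerate each set in these families in order type at most κ, and take all small initial segments. Since small subsets of μ are bounded, this gives an ℵ₀-cover of μ of size μ.

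So we may assume that (ii) holds for some τ < κ, γ < μ and J.

*Step 1: a minimal function.* Call two partial functions on τ *J-different* if the set where both are defined and agree is in J. Call an ordinal-valued function g *rich on* A ⊆ τ if there are μ pairwise J-different functions on A, each less than g outside a set in J. For A ∈ J we regard every g as rich on A.

The constant function γ is rich on τ, and <_J is well founded. Choose a <_J-minimal f: τ → γ+1 that is rich on τ, with witnesses f_ξ (ξ < μ). After changes on sets in J, we may assume that f_ξ(i) < f(i) for all ξ and i.

Let J′ consist of the sets A on which some function g < f is rich. Gluing functions and witnesses shows that J′ is a σ-ideal containing J. It is proper by minimality of f.

Consider the partial functions k with dom k ∉ J′ and k < f on dom k. Let ℱ be a maximal pairwise J-different family of these.

*Step 2: |ℱ| ≤ μ.* Suppose not. Extend each k ∈ ℱ to a total function k̄ by using f outside dom k. By Lemma 5(1), recursively choose disjoint small sets ℱ_η ⊆ ℱ (η < μ) such that each k not chosen before stage η satisfies

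$$\bar k\ge\min\{\bar l:l\in C\}\quad\text{for some nonempty countable }C\subseteq\mathcal F_\eta.$$

Take k ∈ ℱ outside all the ℱ_η, and let g_η be the corresponding minima. On dom k we have g_η ≤ k < f. So at each point of dom k, the function g_η agrees with some member of ℱ_η. Hence the restrictions of the g_η to dom k are J-different from each other and from k. Thus k is rich on dom k, contrary to dom k ∉ J′.

*Step 3: the cover.* By induction and the regularity of κ, there is a single ρ < κ such that each f(i) has a ρ-cover {P_{i,ζ} : ζ < f(i)}. For k ∈ ℱ put

$$Q_k=\big\{\xi<\mu:\{i\in\operatorname{dom}k:f_\xi(i)\in P_{i,k(i)}\}\notin J\big\}.$$

Each Q_k is small. To see this, intersect the graphs of the f_ξ (ξ ∈ Q_k) with the small set ⋃_{i∈dom k} {i} × P_{i,k(i)}. None of the resulting sets is covered by countably many others, so Lemma 5(2) applies.

By Lemma 5(2), fix a small family ℰ of functions τ → ρ such that every function τ → ρ is covered by countably many members of ℰ. Fix an infinite τ′ from Lemma 6. We show that {Q_k : k ∈ ℱ} is a (|ℰ|·τ′)-cover of μ.

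Let u ⊆ μ be small. For each i, choose z(i,ε) < f(i) (ε < ρ) with

$$\{f_\xi(i):\xi\in u\}\subseteq\bigcup_{\varepsilon<\rho}P_{i,z(i,\varepsilon)}.$$

For e ∈ ℰ and k ∈ ℱ, put h_e(i) = z(i,e(i)) and a_{e,k} = {i ∈ dom k : k(i) = h_e(i)}. Choose ℱ^e ⊆ ℱ of size at most τ′ such that each a_{e,k} is covered by countably many sets a_{e,l} with l ∈ ℱ^e.

Let ξ ∈ u. By the choice of ℰ, countably many of the sets

$$A_e=\{i:f_\xi(i)\in P_{i,h_e(i)}\}$$

cover τ. So some A_e is outside J′. By maximality of ℱ, applied to h_e↾A_e, some k ∈ ℱ has A_e ∩ a_{e,k} ∉ J. Then A_e ∩ a_{e,l} ∉ J for some l ∈ ℱ^e, and so ξ ∈ Q_l. Therefore u ⊆ ⋃{Q_l : e ∈ ℰ, l ∈ ℱ^e}. ∎

The next proposition extends the cardinality results of [GS4] to our generic embeddings.

**Proposition 8.** *For every cardinal μ ≥ κ, it is forced that |j(μ)| = T(μ). Moreover, T(T(μ)) = T(μ).*

*Proof.* Take a ρ-cover of μ of size at most μ. For each member P and each β < κ, apply Lemma 5(2) to the graphs of the functions β → P. We obtain a family 𝒬 of size at most μ such that, for every β < κ, each function β → μ is covered by at most ρ functions β → μ from 𝒬.

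Suppose that p ∈ G forces |j(μ)| = μ′, so μ′ ≥ μ. Every function κ → j(μ) in V[G] belongs to N. It is therefore covered by at most j(ρ) = ρ members of j(𝒬) with domain κ. Thus V[G] has functions q_ξ: κ → μ′ (ξ < μ′) such that every function κ → μ′ is covered by at most ρ of them.

By ccc, p forces each q_ξ to be covered by a fixed countable set of functions from V. Also by ccc, each name for a set of at most ρ indices is forced into a ground model set of size at most ρ. Hence T(μ′) ≤ μ′ in V.

Conversely, let ℱ witness the value of T(μ). By κ-completeness and density, every member of j(μ) is represented by a member of ℱ. So

$$\mu'\le T(\mu)\le T(\mu')\le\mu',$$

and both assertions follow. ∎

## 6. Proof of Theorem A

We first construct a generalized Sierpiński or Luzin set of size θ.

**Lemma 9.** *For every infinite δ < κ there is a sequence ⟨y_η : η < θ⟩ in 2^δ such that {η : y_η ∈ Z} is small for each Z ∈ 𝒦_δ.*

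*Proof.* At stage η put Y_η = {y_ζ : ζ < η}. For each infinite cardinal ρ < κ, fix a ρ-cover

$$\{X_{\eta,\rho,\zeta}:\zeta<c(\eta,\rho)\}$$

of Y_η of the least possible cardinality c(η,ρ). Choose y_η outside all members of all the families 𝒦(X_{η′,ρ,ζ}) with η′, ρ, ζ ≤ η. The number of sets to avoid is less than κ if η < κ, and at most |η| otherwise. So it is less than θ ≤ cov(𝒦_δ), and the choice is possible.

Suppose that some member of 𝒦_δ contains f(α) = y_{η_α} for all α < κ, where the η_α strictly increase to γ. Then f is not generic. By Proposition 7, applied to {y_ζ : ζ < γ}, there is ρ < κ with c(η,ρ) ≤ |γ| for all η < γ. Apply Lemma 3 to f and

$$\mathcal P=\{X_{\eta,\rho,\zeta}:\eta<\gamma,\ \zeta<c(\eta,\rho)\}.$$

We get Z ∈ 𝒦(X_{η,ρ,ζ}) with f⁻¹Z positive, where η, ρ, ζ < γ. But the construction gives f(α) ∉ Z for all sufficiently large α, a contradiction. ∎

From now on, fix ρ < κ such that λ has a ρ-cover of size at most λ. Then so does every set of size at most λ. Put **δ = ρ⁺**, so δ < κ.

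The first half of the next proof develops the covering argument of [GS3, Theorem 1.2]. In the second half, Lemma 3 replaces the use of hypothesis (a).

**Lemma 10.** *Let S ⊆ λ⁺ be stationary, and let f_ξ: κ → 2^δ for ξ ∈ S. Let D_η ⊆ 2^δ (η < λ⁺) have size at most λ. Suppose that for all ξ ∈ S and β < κ there is η < ξ with f_ξ[β] ⊆ D_η.*

*Then there are Z_α ∈ 𝒦_δ (α < κ) such that {α : f_ξ(α) ∈ Z_α} is positive for λ⁺ many ξ ∈ S.*

*Proof.* Let 𝒮 be a ρ-cover of λ of size at most λ, consisting of infinite sets and closed under finite unions.

*Claim. For every f: κ → 2^δ there is s ∈ 𝒮 such that (π_s, f) is not generic.*

For each i < δ choose a clopen set E_i ⊆ 2^λ as follows.

* In the random case, require ν{α : f(α)(i) ≠ 1_{E_i}(π(α))} < 1/4.
* In the Cohen case, let E_i be a nonempty basic clopen set such that f(α)(i) has a constant value k_i for a.e. α ∈ π⁻¹E_i.

The union of the finite supports of the E_i is covered by at most ρ members of 𝒮. Since δ = ρ⁺, one s ∈ 𝒮 supports E_i for δ many i. Regard these E_i as subsets of 2^s.

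In the random case, take distinct such indices i_n (n < ω). For m-almost every (x,y) ∈ 2^s × 2^δ, the set {n : y(i_n) ≠ 1_{E_{i_n}}(x)} has asymptotic density 1/2. If (π_s, f) were generic, this would hold at (π_s(α), f(α)) for a.e. α. Bounded convergence would then contradict the bound 1/4.

In the Cohen case, the Δ-system lemma gives a countably infinite set b of such indices for which

$$E=\{x:x\in E_i\text{ for infinitely many }i\in b\}$$

is nonmeager. The Baire set

$$\{(x,y):x\in E,\text{ and }y(i)=k_i\text{ for all }i\in b\text{ with }x\in E_i\}$$

has meager sections, so it is meager. Its preimage under (π_s, f) equals π_s⁻¹E modulo I, and so is positive. This proves the claim.

After shrinking S to a stationary subset, we may assume that one s works for all f_ξ. For each η, fix a ρ-cover 𝒫_η of π_s[κ] × D_η of size at most λ. For ξ ∈ S, apply Lemma 3 to (π_s, f_ξ) and ⋃_{η<ξ} 𝒫_η. It gives η < ξ, X ∈ 𝒫_η and Z ∈ 𝒦(X) such that (π_s, f_ξ)⁻¹Z is positive.

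By Fodor's lemma, η is constant on a stationary set. For that η there are at most λ possibilities for Z, so one Z works for λ⁺ many ξ. Let Z_α = Z[π_s(α)] when this section is in 𝒦, which holds for a.e. α. Otherwise let Z_α = ∅. ∎

### The inequality λ ≤ T(θ)

Choose δ₀ < κ with cov(𝒦_{δ₀}) = θ. By elementarity, the closure of N, and Proposition 8, the space 2^{δ₀} of V[G] is covered by at most T(θ) members of 𝒦_{δ₀}.

Suppose that T(θ) < λ. Each code for one of these sets depends on countably many coordinates of the generic. So all the codes lie in V[G↾s], for some s ⊆ λ in V with |s| < λ. Any δ₀ further coordinates, chosen in V, give a point outside all these sets. This is a contradiction.

### The inequality T(θ) ≤ λ

Let y = ⟨y_η : η < θ⟩ be given by Lemma 9.

*First, θ ≤ λ.* Suppose not, and let S = {ξ < λ⁺ : cf ξ = κ}. For ξ ∈ S choose an increasing cofinal g_ξ: κ → ξ, and put f_ξ(α) = y_{g_ξ(α)}. Lemma 10 applies with D_η = {y_ζ : ζ < η}. For the resulting Z_α, the set

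$$\Big\{\eta<\lambda^+:y_\eta\in\bigcup_{\alpha<\kappa}Z_\alpha\Big\}$$

is cofinal in λ⁺ many ordinals ξ. But by Lemma 9 it has size at most κ, so it is bounded in λ⁺. This is a contradiction.

Now suppose that T(θ) > λ. By Proposition 8, it is forced that j(θ) ≥ λ⁺.

For every β < κ there is a sequence y^β of length β in 2^δ such that each member of 𝒦_δ contains its terms at only countably many indices. This is the usual reflection argument, as in [GS3]. In V[G], take β disjoint blocks of δ generic coordinates. The resulting sequence has the stated property and belongs to N. Since j fixes β and δ, such a sequence exists in V.

Let Y be the set of all terms of y and of the sequences y^β (β < κ). Then |Y| ≤ λ. We claim that the following is forced:

(†) There is a sequence ⟨r_ξ : ξ < λ⁺⟩ of members of j(Y) such that {ξ : r_ξ ∈ Z} is bounded in λ⁺ for every Z ∈ j(𝒦_δ).

If j(κ) ≤ λ⁺, take j(y)↾λ⁺. The sets in question then have size less than j(κ), and so are bounded. If j(κ) > λ⁺, take the term of j(⟨y^β : β < κ⟩) with index λ⁺. The sets in question are then countable. This proves (†).

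Fix a name for such a sequence, and choose f_ξ: κ → Y in V forced to represent r_ξ. Apply Lemma 10 with S = λ⁺∖{0} and D_η = Y for all η. The resulting sequence ⟨Z_α : α < κ⟩ represents some Z ∈ j(𝒦_δ). For λ⁺ many ξ, the statement "r_ξ ∈ Z" has nonzero Boolean value.

On the other hand, by (†) and ccc, there is a single ξ₀ < λ⁺ that is forced to bound {ξ : r_ξ ∈ Z}. This contradiction proves that λ = T(θ).

Finally, Proposition 8 gives T(λ) = λ, and shows that |j(λ)| = λ is forced. This completes the proof of Theorem A. ∎

### Proof of Corollary B

1. We have λ ≤ |B| ≤ 2^κ. If λ < 2^{<κ}, then 2^κ = 2^{<κ} by the result of [GS2] quoted in §1. So suppose that 2^{<κ} ≤ λ. The functions α ↦ x↾α, for x: κ → 2 in V, are pairwise eventually different. They take their values in one set of size at most λ. Hence (2^κ)^V ≤ |j(λ)| = λ.

2. It is forced that |j(κ)| ≤ |j(λ)| = λ, and B preserves cardinals.

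3. Restrict an atomless witnessing probability to any of its Maharam homogeneous components, and normalize. This gives a witnessing probability on κ to which Theorem A applies. So every component has type T(θ), and this cardinal depends only on κ. By Maharam's theorem, the whole measure algebra is isomorphic to that of 2^{T(θ)}. ∎
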